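\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\PN}{\mathcal{PN}}
\newcommand{\dad}{\mathrm{dad}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ev}{\mathrm{ev}}

\theoremstyle{definition}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
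\numberwithin{equation}{section}

\title[Uniqueness of One-Dimensional C$^*$-Diagonals]{Uniqueness of One-Dimensional C$^*$-Diagonals in Classifiable C$^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a unital classifiable C$^*$-algebra has, up to approximate unitary equivalence, at most one C$^*$-diagonal with Cantor spectrum and dynamic asymptotic dimension at most one. The equivalence controls the normalisers as well as the diagonal itself. It follows that such pairs are classified by $K$-theory up to approximate conjugacy. The dimension bound is optimal: uniqueness fails in dimension two, already in the Cuntz algebra $\mathcal{O}_2$.
\end{abstract}

\maketitle

\section*{Introduction}

The existence problem for C$^*$-diagonals in classifiable C$^*$-algebras has recently been solved. Xin Li treated the stably finite case (\cite{Li20}). Evington and Sibbel found principal groupoid models for the stable UCT Kirchberg algebras (\cite{ES26a}) and then for all of them (\cite{ES26b}), and Ivanov and Raad removed the twist from the stably finite models (\cite{IR26}).

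The reason given in \cite{ES26a} for insisting on principal groupoids is the hope of classifying such models by $K$-theory. That goal was formulated by Li, Liao and Winter for diagonals with Cantor spectrum and finite diagonal dimension (\cite{LLW23}), as a counterpart of the Connes--Feldman--Weiss theorem (\cite{CFW81}). In dimension zero it is achieved by Krieger's classification of AF groupoids (\cite{Kr80}). In dimension one, conjugacy is already too fine a relation. The diagonal of a Cantor minimal system remembers the system up to flip conjugacy, whereas the crossed product does not even remember its entropy (\cite{GPS95,BH94}). Moreover, Kopsacheilis and Winter found a one-dimensional diagonal in the CAR algebra that is not conjugate to the standard one (\cite{KW}).

In this paper, we show that uniqueness does hold in dimension one when it is understood as it usually is in C$^*$-algebra theory, that is, up to approximate unitary equivalence. Write $\Nor(D)$ for the set of normalisers of a Cartan subalgebra $D$. Given unital Cartan pairs $(A,D)$ and $(B,E)$, we call a sequence of unital $^*$-homomorphisms $\alpha_n:A\to B$ \emph{approximately Cartan} if
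\[
\dist(\alpha_n(d),E)\to 0 \qquad\text{and}\qquad \dist(\alpha_n(a),\Nor(E))\to 0
\]
for all $d\in D$ and $a\in\Nor(D)$. For Cartan subalgebras $D,E\subseteq A$, we write $D\precsim E$ if some sequence of inner automorphisms is approximately Cartan from $(A,D)$ to $(A,E)$. We say that $D$ and $E$ are \emph{approximately unitarily equivalent} if $D\precsim E$ and $E\precsim D$. It is the condition on normalisers that makes this relation sensitive to the dynamics.

\begin{ithm}\label{thm:unique}
Let $A$ be a unital classifiable C$^*$-algebra. Any two C$^*$-diagonals of $A$ with Cantor spectrum whose Weyl groupoids have dynamic asymptotic dimension at most one are approximately unitarily equivalent.
\end{ithm}

The theorem applies to Kirchberg algebras and to stably finite algebras alike, and the diagonals may be twisted. By \cite[Theorem 6.7]{LLW23}, it covers every untwisted diagonal with Cantor spectrum and diagonal dimension at most one. In particular, the diagonal of Kopsacheilis and Winter is approximately unitarily equivalent to the standard diagonal of the CAR algebra, and so are its finite tensor powers (Corollary~\ref{cor:CAR}).

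We prove Theorem~\ref{thm:unique} for a larger class of Cartan pairs, which we call \emph{locally free} (Definitions~\ref{dfn:lf} and~\ref{dfn:lfpair}). This class also contains the standard Cartan subalgebras of the Cuntz algebras and the simple Cuntz--Krieger algebras. It contains, too, the pairs coming from minimal, amenable, topologically free Cantor actions of non-abelian free groups. The general result concerns arbitrary unital embeddings.

\begin{ithm}\label{thm:general}
Let $(A,D)$ and $(B,E)$ be locally free pairs and let $\alpha:A\to B$ be a unital $^*$-homomorphism. Then there are unitaries $u_n\in B$ such that $(\Ad(u_n)\circ\alpha)_{n=1}^\infty$ is approximately Cartan.
\end{ithm}

Together with the classification of the ambient algebras, this gives a classification of pairs by $K$-theory.

\begin{icor}\label{cor:classification}
For locally free pairs $(A,D)$ and $(B,E)$, the following are equivalent.
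\begin{enumerate}[(i)]
\item $(K_0(A),K_0(A)^+,[1_A]_0,K_1(A))\cong(K_0(B),K_0(B)^+,[1_B]_0,K_1(B))$.
\item There are approximately Cartan sequences of isomorphisms $A\to B$ and $B\to A$.
\end{enumerate}
\end{icor}

For example, the determinant by which Matsumoto and Matui distinguish Cartan subalgebras in isomorphic Cuntz--Krieger algebras (\cite{MM14}) is not an invariant of approximate conjugacy. The diagonal of $\O_\infty$ found by Evington and Sibbel has a spectrum of positive dimension, so it is not covered by Theorem~\ref{thm:general}. It nevertheless belongs to the same equivalence class as the locally free examples.

\begin{ithm}\label{thm:Oinfty}
The C$^*$-diagonal of $\O_\infty$ constructed in \cite[Theorem D]{ES26a} is approximately unitarily equivalent to the standard Cartan subalgebra of $\O_\infty$.
\end{ithm}

Our last result shows that the dimension bound in Theorem~\ref{thm:unique} cannot be raised.

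\begin{ithm}\label{thm:sharp}
For each $n\geq1$, there is a C$^*$-diagonal $D_n\subseteq\O_2$ with Cantor spectrum whose Weyl groupoid has dynamic asymptotic dimension $n$, and such that $D_n\not\precsim D_m$ whenever $m<n$.
\end{ithm}

The closest earlier result is due to Lin and Matui, who proved that two Cantor minimal systems have isomorphic crossed products precisely when they are approximately $K$-conjugate (\cite{LM05}). Corollary~\ref{cor:classification} is a theorem of this kind for one-dimensional groupoids, including the purely infinite ones. Elliott and Niu have recently classified Cartan pairs after uniform tracial completion (\cite{EN26a,EN26b}). Their results need no bound on the dynamic asymptotic dimension, but they require traces and do not concern the operator norm.

The proof rests on the observation that the relations among finitely many normalisers of a one-dimensional diagonal all follow from a free presentation. We obtain this from the two-piece decompositions of Guentner, Willett and Yu (\cite{GWY17}). It allows us to approximate the pair by C$^*$-algebras of separated graphs, as Ara and Exel did for certain partial actions of free groups (\cite{AE14}). The generators of these algebras can be deformed independently of each other. After a correction in $K_1$, an idea familiar from R\o rdam's work on Cuntz--Krieger algebras (\cite{Ro95}), they can be deformed into normalisers of the second diagonal. The classification of embeddings then turns this homotopy into an approximate unitary equivalence.

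We do not obtain a classification of all finite-dimensional diagonals. Theorem~\ref{thm:sharp} shows that none is possible in these terms by the $K$-theory of the ambient algebra. Our results also say nothing about algebras with torsion in $K_1$, as these contain no locally free Cartan subalgebra (Remark~\ref{rmk:limits}).

\section{Preliminaries}

\subsection{Classifiable C*-algebras}\label{subsec:classifiable}

In this paper, \emph{classifiable} means unital, simple, separable, nuclear, $\mathcal Z$-stable and satisfying the UCT. Such an algebra $B$ is either a Kirchberg algebra, or is stably finite with a tracial state and stable rank one. In both cases, non-zero projections with the same $K_0$-class are Murray--von Neumann equivalent. Moreover, a unitary in a non-zero corner with trivial $K_1$-class is homotopic to the unit of that corner. Kirchberg algebras have real rank zero. In the stably finite case, $B$ has real rank zero if and only if $K_0(B)$ has dense image in $\mathrm{Aff}\,T(B)$. See \cite{Ro02,Ro04} for these facts.

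We write $B_\infty=\ell^\infty(B)/c_0(B)$, regard $B$ as a subalgebra of $B_\infty$, and denote total $K$-theory by $\underline K$. We use the following two known results.

\begin{thm}\label{thm:known}
Let $A$ and $B$ be classifiable C$^*$-algebras of real rank zero.
\begin{enumerate}[(i)]
\item Two unital $^*$-homomorphisms $A\to B_\infty$ that agree on $\underline K(A)$ are approximately unitarily equivalent.
\item The natural map $\underline K(B_\infty)\to\prod_n\underline K(B)/\bigoplus_n\underline K(B)$ is injective.
\end{enumerate}
\end{thm}

When $B$ is purely infinite, (i) is the uniqueness theorem of Kirchberg and Phillips in the form given in \cite[Section 8]{Ga24}, combined with \cite{DL96}. When $B$ is stably finite, it is a case of \cite[Theorem 1.1]{CGSTW}. Indeed, the maps are full as $A$ is simple, and in real rank zero the tracial and algebraic $K_1$ parts of the invariant are determined by $K$-theory. For (ii), see \cite[Section 4]{DE02} or \cite{GL00}. The point is that $K_1(\ell^\infty(B))=\prod_nK_1(B)$ and that $K_0(\ell^\infty(B))$ is a pure subgroup of $\prod_nK_0(B)$; the Bockstein sequences then give injectivity with coefficients.

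\begin{cor}\label{cor:homotopy}
Let $A$ and $B$ be as above and let $\Psi:A\to C([0,1],B)_\infty$ be a unital $^*$-homomorphism. Then the two maps $\ev_0\circ\Psi,\ \ev_1\circ\Psi:A\to B_\infty$ are approximately unitarily equivalent.
\end{cor}
\begin{proof}
The evaluations at $0$ and $1$ agree on $\underline K(C([0,1],B))$. By naturality, the two maps therefore agree on $\underline K(A)$ after composition with the injection in Theorem~\ref{thm:known}(ii). Now apply Theorem~\ref{thm:known}(i).
\end{proof}

\subsection{Cartan subalgebras and their normalisers}\label{subsec:cartan}

Let $D=C(X)$ be a Cartan subalgebra of a unital separable C$^*$-algebra $A$. By \cite{Ku86,Re08}, we have $A=C_r^*(\G,\Sigma)$ for a twist $\Sigma$ over a topologically principal, second-countable, Hausdorff, \'etale groupoid $\G$ with unit space $X$, called the \emph{Weyl groupoid}. The subalgebra $D$ is a C$^*$-diagonal exactly when $\G$ is principal. Invariant probability measures on $X$ induce tracial states on $A$, and for a diagonal every tracial state arises in this way.

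If $A$ is simple, then $\G$ is minimal. If $A$ is nuclear, then $\G$ is amenable (\cite{Ta14}), so every $^*$-homomorphism from $C_c(\G,\Sigma)$ to a C$^*$-algebra extends to $A$.

Elements of $A$ can be viewed as sections of a line bundle over $\G$, with supremum norm dominated by the C$^*$-norm. The \emph{support} of an element is the open set on which it does not vanish, and the normalisers are the elements whose support is a bisection. In particular, a sum of normalisers $a_j$ with $a_i^*a_j=a_ia_j^*=0$ for $i\neq j$ is a normaliser. We call such a sum \emph{orthogonal}.

Let $\PN(D)$ denote the set of partial isometries in $\Nor(D)$. Their supports are compact open bisections, and two of them at distance less than $1$ have the same support. If $X$ is a Cantor space, then line bundles over its clopen subsets are trivial, so every compact open bisection is the support of an element of $\PN(D)$.

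The next lemma reduces the number of normalisers that we need to consider.

\begin{lem}\label{lem:cover}
Let $(A,D)$ and $(B,E)$ be unital Cartan pairs, and let $\V\subseteq\PN(D)$ be a set whose supports cover the Weyl groupoid of $D$. Let $\alpha_n:A\to B$ be unital $^*$-homomorphisms with $\dist(\alpha_n(d),E)\to0$ for $d\in D$ and $\dist(\alpha_n(v),\Nor(E))\to0$ for $v\in\V$. Then $(\alpha_n)$ is approximately Cartan.
\end{lem}
\begin{proof}
Let $a\in\Nor(D)$. After multiplying $a$ by a function of $|a|$, which changes it by an arbitrarily small amount, we may assume that its support is relatively compact. Cover this support by finitely many disjoint compact open sets, each contained in the support of an element of $\V$. This writes $a$ as an orthogonal sum $\sum_{j=1}^kv_jd_j$ with $v_j\in\V$ and $d_j\in D$.

Choose $b_{j,n}\in\Nor(E)$ with $\|\alpha_n(v_jd_j)-b_{j,n}\|\to0$, and fix $\delta>0$. For large $n$, we have $\|b_{i,n}^*b_{j,n}\|<\delta^2$ and $\|b_{i,n}b_{j,n}^*\|<\delta^2$ whenever $i\ne j$. Let $h:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,\infty)$. As the elements $|b_{j,n}|$ and $|b_{j,n}^*|$ lie in the commutative algebra $E$, the sum $\sum_jb_{j,n}h(|b_{j,n}|)$ is orthogonal. It is therefore a normaliser, and it lies within $2k\delta$ of $\sum_jb_{j,n}$.
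\end{proof}

\subsection{Dimension and comparison for groupoids}\label{subsec:groupoids}

Let $\G$ be an \'etale groupoid whose unit space $X$ is a Cantor space. For $K\subseteq\G$ and $U\subseteq X$, write $K|_U$ for the set of arrows in $K$ with source and range in $U$. The \emph{dynamic asymptotic dimension} $\dad(\G)$ is the least $d$ with the following property: for each compact open $K\subseteq\G$, there is a clopen cover $U_0,\dots,U_d$ of $X$ such that each $K|_{U_i}$ generates a relatively compact subgroupoid (\cite{GWY17}). We have $\dad(\G\times\H)\le\dad(\G)+\dad(\H)$ by \cite{Bo24}.

A subgroupoid is \emph{elementary} if it is compact, open and principal, and contains $X$. The groupoid $\G$ is \emph{almost finite} if, for each compact $C\subseteq \G$ and $\varepsilon>0$, there is an elementary subgroupoid $\K$ with $|C\K x\setminus\K x|<\varepsilon|\K x|$ for all $x\in X$ (\cite{Ma12}). We shall use three standard consequences when $\G$ is minimal. As $C$ grows and $\varepsilon\to0$, the orbits of $\K$ become uniformly large, and all weak$^*$ cluster points of the uniform measures on these orbits are $\G$-invariant. Also, for a fixed compact open bisection $V$, the measure of $s(V\setminus\K)$ tends to zero uniformly over all invariant probability measures.

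A minimal groupoid $\G$ is \emph{purely infinite} if, for any non-empty clopen sets $U,V\subseteq X$, some compact open bisection has source $U$ and range inside $V$. Finally, $H_0(\G)$ is the quotient of $C(X,\Z)$ by the elements $1_{r(V)}-1_{s(V)}$, where $V$ runs over the compact open bisections.

\begin{thm}\label{thm:dichotomy}
Let $\G$ be a minimal, amenable, second-countable, Hausdorff, \'etale groupoid whose unit space is a Cantor space.
\begin{enumerate}[(i)]
\item If $\G$ has no invariant probability measure, then it is purely infinite (\cite[Theorem 1]{ET26} in the principal case and \cite{LMW26} in general).
\item If $\G$ is principal and has an invariant probability measure, then it is almost finite (\cite[Theorem 1]{ET26}).
\item Suppose that $\G$ is almost finite and let $U,V$ be non-empty clopen sets. If $\mu(U)<\mu(V)$ for all invariant probability measures $\mu$, then a compact open bisection maps $U$ into $V$. If $[1_U]=[1_V]$ in $H_0(\G)$, then a compact open bisection maps $U$ onto $V$ (\cite[Lemma 6.7 and Theorem 6.12]{Ma12}).
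\end{enumerate}
\end{thm}

\subsection{Frames}\label{subsec:frames}

We now describe the algebras by which a Cartan pair $(A,D)$ will be approximated.

\begin{dfn}
A \emph{frame} in $(A,D)$ consists of a finite set $\P$ of non-zero projections in $D$ with sum $1$, and a finite family $(v_e)_{e\in I}$ of non-zero elements of $\PN(D)$ whose initial and final projections lie in $C^*(\P)$. The \emph{frame algebra} $U$ is the universal unital C$^*$-algebra generated by a unital copy of $C^*(\P)$ and partial isometries $t_e$ with
\begin{equation}\label{eq:frame}
t_e^*t_e=v_e^*v_e,\qquad t_et_e^*=v_ev_e^*\qquad(e\in I).
\end{equation}
We write $\pi:U\to A$ for the $^*$-homomorphism that fixes $\P$ and sends $t_e$ to $v_e$.

Given a Cartan pair $(B,E)$, a unital $^*$-homomorphism $\beta:U\to B$ is \emph{monomial} if $\beta(\P)\subseteq E$ and $\beta(t_e)\in\PN(E)$ for all $e$. An element of $U$ is \emph{monomial} if every monomial $^*$-homomorphism, to any Cartan pair $(B,E)$, sends it into $\PN(E)$.
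\end{dfn}

Identify $K_0(C^*(\P))$ with $\Z^\P$, and define $\partial:\Z^I\to\Z^\P$ by $\partial(e)=[v_ev_e^*]_0-[v_e^*v_e]_0$. We write $\Delta_m\subseteq M_m$ for the diagonal matrices.

\begin{lem}\label{lem:frameK}
The inclusion $C^*(\P)\subseteq U$ induces an isomorphism $\operatorname{coker}\partial\cong K_0(U)$. The group $K_1(U)$ is free abelian, and each of its elements is represented by a unitary $u\in M_m(U)$, for some $m$, such that $\pi(u)$ normalises $D\otimes\Delta_m$.
\end{lem}
\begin{proof}
Form a separated graph with vertex set $\P\sqcup I$ in which each vertex $e\in I$ emits two groups of edges. The first group has one edge to each $p\in\P$ with $p\le v_e^*v_e$, and the second has one edge to each $p\le v_ev_e^*$. Let $x_e$ and $y_e$ be the sums of the edges in these groups, taken in the C$^*$-algebra of the separated graph. Comparing universal properties, we see that $t_e\mapsto y_e^*x_e$ identifies $U$ with the full corner defined by the vertices in $\P$.

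By \cite[Theorem 5.2]{AG11}, the groups $K_0$ and $K_1$ of a finitely separated graph algebra are the cokernel and kernel of the map that sends a group of edges to its source minus the sum of its ranges. Here the classes of vertices correspond to the standard generators. Eliminating the vertices in $I$ gives the claim about $K_0(U)$, and shows that $K_1(U)\cong\ker\partial$.

Let $x\in\ker\partial$. Let $t$ be a diagonal matrix with $x_e$ entries equal to $t_e$ when $x_e>0$, and $|x_e|$ entries equal to $t_e^*$ when $x_e<0$. Each $p\in\P$ occurs equally often in $t^*t$ and in $tt^*$. Hence, there is a partial isometry $s$ over $C^*(\P)$ from $tt^*$ to $t^*t$ which is a partial permutation matrix over each $p$. Then $u_x=st+(1-t^*t)$ is a unitary whose image under $\pi$ is a normaliser.

To see that the classes $[u_x]_1$ exhaust $K_1(U)$, take a unital Kirchberg algebra $C$ with $K_0(C)=0$ and $K_1(C)=\Z^I$. All non-zero projections in $C$ are equivalent, so there is a unital $^*$-homomorphism $\beta_0:U\to C$ that is non-zero on each $p\in\P$. Let $z_e$ be a unitary in the corner of $\beta_0(t_e^*t_e)$ with $K_1$-class $e$. Define $\beta_1:U\to C$ by $\beta_1|_\P=\beta_0|_\P$ and $\beta_1(t_e)=\beta_0(t_e)z_e$.

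The homomorphism $\delta=K_1(\beta_1)-K_1(\beta_0):K_1(U)\to\Z^I$ sends $[u_x]_1$ to $x$. Its image thus contains $\ker\partial$, and has no larger rank. As $\Z^I/\ker\partial$ is torsion-free, the image equals $\ker\partial$. A surjection between free abelian groups of the same finite rank is injective, so every element of $K_1(U)$ has the form $[u_x]_1$.
\end{proof}

\section{Locally free groupoids}

Let $\G$ be an \'etale groupoid whose unit space $X$ is a Cantor space. Given compact open bisections $V_1,\dots,V_k$ and an element $u$ of the free group $\F_k$, we write $V_u$ for the product of the $V_i^{\pm1}$ along the reduced word $u$. The empty product is $X$.

\begin{dfn}\label{dfn:lf}
The groupoid $\G$ is \emph{locally free} if, for each compact open $K\subseteq\G$, there are compact open bisections $V_1,\dots,V_k$ and a locally constant map $w:K\to\F_k$ such that
\begin{enumerate}[(i)]
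\item $g\in V_{w(g)}$ for all $g\in K$, and
\item $w(gh)=w(g)w(h)$ whenever $g$, $h$ and $gh$ all lie in $K$.
\end{enumerate}
\end{dfn}

\begin{dfn}\label{dfn:lfpair}
A Cartan pair $(A,D)$ is a \emph{locally free pair} if $A$ is classifiable, $D$ has Cantor spectrum and a locally free Weyl groupoid, and $D$ is a C$^*$-diagonal in case $A$ is stably finite.
\end{dfn}

The transformation groupoid of a free group is locally free, with $w$ the canonical cocycle. For non-abelian free groups, the minimal, amenable, topologically free actions have UCT Kirchberg crossed products (\cite{GGKN23}), so they give locally free pairs. The groupoids of the Cuntz algebras and the simple Cuntz--Krieger algebras are locally free as well. There, $w$ takes the value $\mu\nu^{-1}$ on the support of $s_\mu s_\nu^*$. The examples that matter most to us come from the following result.

\begin{prop}\label{prop:dad}
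If $\G$ is principal and $\dad(\G)\le1$, then $\G$ is locally free.
\end{prop}
\begin{proof}
Let $K$ be compact and open. We may assume that $K=K^{-1}$ and $X\subseteq K$. Choose a clopen cover $U_0,U_1$ of $X$ such that $K^3|_{U_i}$ generates a relatively compact subgroupoid $\mathcal L_i$. Let $O_i=r(KU_i)$, and let $\H_i$ be the subgroupoid generated by $X\cup K|_{O_i}$.

Joining each point of $O_i$ to $U_i$ by an arrow in $K$ shows that $\H_i\subseteq X\cup K\mathcal L_iK$. So the orbits of $\H_i$ have bounded size. As $\G$ is principal, $\H_i$ is a finite power of its generating set, and hence is elementary. If $g,h,gh\in K$ and $s(h)\in U_i$, then $s(h)$, $r(h)$ and $r(gh)$ lie in $O_i$. Thus,
\begin{equation}\label{eq:triangle}
g,h,gh\in K\quad\Longrightarrow\quad g,h,gh\in\H_i\ \text{ for some }i\in\{0,1\}.
\end{equation}
In particular, $K\subseteq\H_0\cup\H_1$.

Put $\H=\H_0\cap\H_1$. Choose a clopen set $T$ meeting each $\H$-orbit exactly once, and clopen sets $T_i\subseteq T$ meeting each $\H_i$-orbit exactly once. Consider the arrows of $\H$ from $T$ to $X\setminus T$ and, for $i=0,1$, the arrows of $\H_i$ from $T_i$ to $T\setminus T_i$. Partition each of these three compact open sets into compact open bisections. List all the pieces as $V_1,\dots,V_k$, each labelled by its own generator of $\F_k$.

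For $x\in X$, let $t(x)\in T$ be the point in the $\H$-orbit of $x$, and let $a(x)$ be the label of the arrow from $t(x)$ to $x$. For $y\in T$, let $b_i(y)$ be the label of the arrow in $\H_i$ from $T_i$ to $y$. Units are labelled by the identity. Set $c_i(x)=a(x)b_i(t(x))$ and
\begin{equation}
w(g)=c_i(r(g))\,c_i(s(g))^{-1}\qquad(g\in\H_i).
\end{equation}
For $g\in\H$, we have $t(r(g))=t(s(g))$, so both formulas give $a(r(g))a(s(g))^{-1}$. Hence, $w$ is well defined and locally constant on $\H_0\cup\H_1$.

The word $c_i(r(g))c_i(s(g))^{-1}$ describes a product of arrows from $s(g)$ to $r(g)$, which equals $g$ by principality. Cancelling adjacent inverse letters does not change this product, so (i) holds. Finally, $w$ is a cocycle on each $\H_i$, so (ii) follows from \eqref{eq:triangle}.
\end{proof}

We next show that local freeness allows the whole algebra to be lifted, approximately, to frame algebras.

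\begin{prop}\label{prop:lift}
Let $(A,D)$ be a locally free pair. Let $\V$ be a countable dense subset of $\PN(D)$ containing the projections of $D$. Then there are frames in $(A,D)$, with partitions $\P_n$ and canonical maps $\pi_n:U_n\to A$, and a unital $^*$-homomorphism
\[
\Lambda:A\to\textstyle\prod_nU_n\big/\bigoplus_nU_n
\]
with the following properties.
\begin{enumerate}[(i)]
\item If $(a_n)$ represents $\Lambda(a)$, then $\pi_n(a_n)\to a$.
\item Each projection $q\in D$ lies in $C^*(\P_n)$ for large $n$, and $\Lambda(q)$ is represented by these copies of $q$.
\item For $v\in\V$, the element $\Lambda(v)$ is represented by a sequence of monomial elements.
\end{enumerate}
\end{prop}
\begin{proof}
Write $A=C_r^*(\G,\Sigma)$. Let $K_1\subseteq K_2\subseteq\cdots$ be symmetric compact open sets that contain the unit space and exhaust $\G$.

\emph{Step 1: an exact lift over $K_n$.} Fix $n$, take $V_1,\dots,V_k$ and $w$ for $K_n$ as in Definition~\ref{dfn:lf}, and choose $v_i\in\PN(D)$ with support $V_i$. Let $C_n$ be the universal unital C$^*$-algebra generated by a unital copy of $D$ and partial isometries $t_1,\dots,t_k$ with
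\begin{equation}
t_i^*t_i=v_i^*v_i,\qquad t_ift_i^*=v_ifv_i^*\qquad(f\in D).
\end{equation}
It maps to $A$ by $t_i\mapsto v_i$. For $u\in\F_k$, let $t_u$ and $v_u$ be the products along the reduced word $u$. Induction on word length shows that both families $x=t$ and $x=v$ satisfy
\begin{equation}\label{eq:rules}
x_uf=(v_ufv_u^*)x_u,\qquad x_u^*=x_{u^{-1}},\qquad x_ux_{u'}=x_{uu'}\,(v_uv_{u'})^*(v_uv_{u'}).
\end{equation}

Let $a\in C_c(\G,\Sigma)$ be supported in $K_n$. Its restriction to $w^{-1}(u)$ is supported in $V_u$, so it equals $v_uf_u$ for a unique $f_u\in v_u^*v_uD$. Define
\begin{equation}
\lambda_n(a)=\sum_ut_uf_u\in C_n.
\end{equation}
This is a linear lift of $a$. Condition (ii) of Definition~\ref{dfn:lf} shows that $w$ is trivial on units and respects inverses. So $\lambda_n$ is the identity on $D$ and preserves adjoints.

Suppose that $a$ and $b$ are supported in $w^{-1}(u)$ and $w^{-1}(u')$, and that the product of their supports lies in $K_n$. Then $ab$ is supported in $w^{-1}(uu')$, and \eqref{eq:rules} gives $\lambda_n(ab)=\lambda_n(a)\lambda_n(b)$. By linearity, for any $a,b\in C_c(\G,\Sigma)$ this identity holds for all large $n$. Therefore, the maps $\lambda_n$ induce a $^*$-homomorphism $C_c(\G,\Sigma)\to\prod_nC_n/\bigoplus_nC_n$. As $\G$ is amenable, it extends to $A$, and so
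\begin{equation}\label{eq:norm}
\limsup_n\|\lambda_n(a)\|\le\|a\|\qquad(a\in C_c(\G,\Sigma)).
\end{equation}

\emph{Step 2: $C_n$ is a limit of frame algebras.} Choose successively finer partitions of unity $\mathcal Q_1,\mathcal Q_2,\dots$ by non-zero projections that together generate $D$. Arrange that $v_i^*v_i\in C^*(\mathcal Q_1)$ and $v_i\mathcal Q_jv_i^*\subseteq C^*(\mathcal Q_{j+1})$ for all $i$ and $j$. Let $U_{n,j}$ be the algebra of the frame formed by $\mathcal Q_{j+1}$ and the elements $v_ip$, for $p\in\mathcal Q_j$ with $p\le v_i^*v_i$. Denote its generators by $t_{i,p}$.

Sending $t_{i,p}$ to $\sum_{p'\le p}t_{i,p'}$ defines connecting maps $U_{n,j}\to U_{n,j+1}$. The inductive limit has the universal property of $C_n$, with $t_i=\sum_pt_{i,p}$. We use the same formula to define $t_i$, and hence $t_u$, in each $U_{n,j}$. For a fixed word $u$ and a fixed projection $q\le v_u^*v_u$ in $D$, the identities
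\begin{equation}\label{eq:finite}
(t_uq)^*(t_uq)=q,\qquad(t_uq)(t_uq)^*=v_uqv_u^*
\end{equation}
hold in $U_{n,j}$ for all large $j$. Indeed, they use the covariance relations for only finitely many projections.

Now let $v\in\PN(D)$ be supported in $K_n$. The coefficients $f_u$ of $\lambda_n(v)$ are unimodular functions on disjoint clopen sets. Approximating them by locally constant functions, we approximate $\lambda_n(v)$ by a finite sum $\sum_lc_lt_{u_l}q_l$. Here $|c_l|=1$, the projections $q_l\le v_{u_l}^*v_{u_l}$ are mutually orthogonal, and so are the projections $v_{u_l}q_lv_{u_l}^*$. For large $j$, it follows from \eqref{eq:finite} that any monomial $^*$-homomorphism on $U_{n,j}$ sends this expression to an orthogonal sum of normalising partial isometries. The expression therefore defines a monomial element of $U_{n,j}$.

\emph{Step 3: a diagonal argument.} Let $\mathcal A\subseteq C_c(\G,\Sigma)$ be the $^*$-algebra over $\Q[i]$ generated by $\V$. It is countable and dense in $A$. Enumerate its elements, and also the identities that give its sums, products, adjoints and scalar multiples.

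For each $n$, consider those $a$ among the first $n$ elements that are supported in $K_n$. For large $j$, choose $\tilde\lambda_n(a)\in U_{n,j}$ whose image in $C_n$ is within $1/n$ of $\lambda_n(a)$. We take a monomial element when $a\in\V$, and $a$ itself when $a$ is a projection in $D$. The norm in an inductive limit is the limit of the norms at the finite stages. So we can increase $j$ until the norms of these elements, and their defects in those of the first $n$ identities that involve only them, exceed the corresponding norms in $C_n$ by less than $1/n$. Let $U_n=U_{n,j}$ for this $j$.

By Step 1, the map $a\mapsto(\tilde\lambda_n(a))_n$ induces a $^*$-homomorphism on $\mathcal A$, and it is contractive by \eqref{eq:norm}. Its extension $\Lambda$ to $A$ has the required properties.
\end{proof}

A first consequence is that the $K$-theory of a locally free pair is carried by its normalisers. For untwisted principal groupoids of small dimension, results of this kind were proved in \cite{BDGW23}.

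\begin{cor}\label{cor:K}
Let $(A,D)$ be a locally free pair with Weyl groupoid $\G$. Then the natural map $H_0(\G)\to K_0(A)$ is an isomorphism. Moreover, each element of $K_1(A)$ is represented by a unitary in some $M_m(A)$ that normalises $D\otimes\Delta_m$.
\end{cor}
\begin{proof}
Let $a$ be a projection or a unitary in a matrix algebra over $A$. Then $\Lambda(a)$ is represented by a sequence $(a_n)$ of elements of the same kind, and $\pi_n(a_n)\to a$. So the class of $a$ comes from $K_*(U_n)$ for large $n$. Lemma~\ref{lem:frameK} now gives surjectivity in degree zero and the claim about $K_1(A)$.

Suppose that $f\in C(\G^{(0)},\Z)$ has trivial class in $K_0(A)$. Then $f=[q]_0-[q']_0$ for projections $q,q'\in D\otimes\Delta_m$ that are equivalent in $M_m(A)$. Applying $\Lambda$ and Proposition~\ref{prop:lift}(ii), we find that $q$ and $q'$ are equivalent in $M_m(U_n)$ for large $n$. By Lemma~\ref{lem:frameK}, $f$ lies in the image of $\partial$. Hence, it is trivial in $H_0(\G)$.
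\end{proof}

Using comparison, we can bring these representatives out of the matrix algebras and into any given corner. The argument for (iii) below adapts Matui's proof that the index map is surjective (\cite[Section 7]{Ma12}).

\begin{prop}\label{prop:target}
Let $(B,E)$ be a locally free pair. Then $B$ has real rank zero, and the following hold.
\begin{enumerate}[(i)]
\item For any non-zero projections $p_1,\dots,p_k\in B$ with sum $1$, there are non-zero projections $q_1,\dots,q_k\in E$ with sum $1$ and $[q_i]_0=[p_i]_0$.
\item Non-zero projections in $E$ with the same class in $K_0(B)$ are equivalent via an element of $\PN(E)$.
\item For each non-zero projection $q\in E$, every element of $K_1(qBq)$ is represented by a unitary of $qBq$ that lies in $\PN(E)$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $B=C_r^*(\H,\Sigma)$ and $E=C(Y)$. We identify projections in $E$ with clopen sets, and $K_0(B)$ with $H_0(\H)$.

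Suppose first that $B$ is a Kirchberg algebra. Then $\H$ has no invariant probability measure, so it is purely infinite by Theorem~\ref{thm:dichotomy}(i). Consider the semigroup of non-empty compact open subsets of $Y\times\N$, taken up to equivalence by compact open bisections. Each such set can be moved onto a proper subset of any other, so every equation $x+z=y$ in this semigroup has a solution $z$. It is therefore a group, and so coincides with its Grothendieck group $H_0(\H)$.

This proves (ii). It also shows that any class is represented by a non-empty proper clopen subset of any given non-empty clopen set, and (i) follows by induction on $k$. For (iii), take a normalising unitary $u\in M_m(B)$ in the given class, using Corollary~\ref{cor:K}. A bisection moving $Y\times\{1,\dots,m\}$ into $q$ gives a normalising partial isometry $y$, and $yuy^*+(q-yy^*)$ is as required.

Now suppose that $B$ is stably finite. Then $\H$ is principal and, by Theorem~\ref{thm:dichotomy}(ii), almost finite. Statement (ii) follows from Theorem~\ref{thm:dichotomy}(iii).

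The tracial states on $B$ are the invariant measures, so the real functions $f\in C(Y)$ give a dense subset of $\mathrm{Aff}\,T(B)$. Let $f$ be locally constant and let $\K$ be an elementary subgroupoid with large orbits. Choose $g\in C(Y,\Z)$ whose sum over each $\K$-orbit is within $1$ of that of $f$. Then $f-g$ has a uniformly small integral against all invariant measures. Thus, $K_0(B)$ has dense image in $\mathrm{Aff}\,T(B)$, and $B$ has real rank zero.

For (i), it is enough, by induction, to find a non-empty proper clopen subset of $q$ in the class of $f\in C(Y,\Z)$, given that $0<\int f\,d\mu<\mu(q)$ for all invariant probability measures $\mu$. If $\K$ is sufficiently invariant, then the same strict inequalities hold for the uniform measure on each $\K$-orbit $O$. Select $\sum_{y\in O}f(y)$ points of $O\cap q$ in a locally constant way. This gives the required subset.

For (iii), again take a normalising unitary $u\in M_m(B)$ in the given class. Its support $V$ is a bisection of $\H\times\{1,\dots,m\}^2$. For an elementary subgroupoid $\K$, put $\K_m=\K\times\{1,\dots,m\}^2$ and $W=s(V\setminus\K_m)$. Choose $\K$ so that the total measure of $W$ is less than $\mu(q)$ for every invariant probability measure $\mu$.

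The bisection $V\cap\K_m$ defines a partial bijection of each finite $\K_m$-orbit. These extend to permutations in a locally constant way. Hence, there is a normalising unitary $u'$ supported in $\K_m$ with $u'(1-1_W)=u(1-1_W)$. The elements supported in $\K_m$ form a finite direct sum of matrix algebras over totally disconnected spaces, so $[u']_1=0$. Therefore, $[u]_1$ is represented by the normalising unitary $u'^*u1_W$ in the corner of $1_W$. By Theorem~\ref{thm:dichotomy}(iii), applied to the $m$ layers of $W$ in turn, a bisection moves $W$ into $q$. We conclude as in the purely infinite case.
\end{proof}

\section{Main results}

We start with Theorem~\ref{thm:general}. Its proof uses the fact that \eqref{eq:frame} imposes no relations between different generators $t_e$.

\begin{lem}\label{lem:straighten}
Let $(B,E)$ be a locally free pair and let $U$ be a frame algebra. Let $\gamma:U\to B$ be a unital $^*$-homomorphism with $\gamma(p)\neq0$ for all $p\in\P$. Then there is a unitary $z\in B$ such that $\Ad(z)\circ\gamma$ is homotopic to a monomial $^*$-homomorphism.
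\end{lem}
\begin{proof}
By Proposition~\ref{prop:target}(i), there are non-zero projections $q_p\in E$ with sum $1$ and $[q_p]_0=[\gamma(p)]_0$. Adding up partial isometries from $\gamma(p)$ to $q_p$ gives a unitary $z$ with $z\gamma(p)z^*=q_p$ for all $p\in\P$. Put $\gamma'=\Ad(z)\circ\gamma$.

Fix $e\in I$. The initial and final projections of $\gamma'(t_e)$ are non-zero, lie in $E$, and have the same $K_0$-class. By Proposition~\ref{prop:target}(ii), some $n_e\in\PN(E)$ has the same initial and final projections. Then $n_e^*\gamma'(t_e)$ is a unitary in the corner of $n_e^*n_e$. By Proposition~\ref{prop:target}(iii), it has the same $K_1$-class as a unitary $m_e\in\PN(E)$ in that corner, and so the two are homotopic there.

Multiplying this homotopy by $n_e$, we obtain a path of partial isometries from $\gamma'(t_e)$ to $n_em_e\in\PN(E)$ with constant initial and final projections. These paths, together with the constant projections $q_p$, satisfy \eqref{eq:frame} in $C([0,1],B)$. They define the required homotopy.
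\end{proof}

\begin{thm}[Theorem~\ref{thm:general}]
Let $(A,D)$ and $(B,E)$ be locally free pairs and let $\alpha:A\to B$ be a unital $^*$-homomorphism. Then there are unitaries $u_n\in B$ such that $(\Ad(u_n)\circ\alpha)_{n=1}^\infty$ is approximately Cartan.
\end{thm}
\begin{proof}
Take $\V$, $\pi_n:U_n\to A$ and $\Lambda$ as in Proposition~\ref{prop:lift}. Since $A$ is simple, $\alpha$ is injective, so Lemma~\ref{lem:straighten} applies to each $\alpha\circ\pi_n$. We obtain unitaries $z_n\in B$ and unital $^*$-homomorphisms $\Gamma_n:U_n\to C([0,1],B)$ such that
\begin{equation}
\ev_0\circ\Gamma_n=\Ad(z_n)\circ\alpha\circ\pi_n
\end{equation}
and $\beta_n=\ev_1\circ\Gamma_n$ is monomial.

Let $\Psi:A\to C([0,1],B)_\infty$ be the composition of $\Lambda$ with the map induced by $(\Gamma_n)$. By Proposition~\ref{prop:lift}(i), we have $\ev_0\circ\Psi=\Ad(z)\circ\alpha$, where $z\in B_\infty$ is represented by $(z_n)$. Put $\Phi=\ev_1\circ\Psi$. By Proposition~\ref{prop:lift}(ii) and (iii), $\Phi(q)$ is represented by a sequence in $E$ for each projection $q\in D$, and $\Phi(v)$ is represented by a sequence in $\PN(E)$ for each $v\in\V$.

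Both $A$ and $B$ have real rank zero by Proposition~\ref{prop:target}. Hence, $\alpha$ and $\Phi$ are approximately unitarily equivalent in $B_\infty$ by Corollary~\ref{cor:homotopy}. Given $\varepsilon>0$ and a finite subset of $\V$, choose a unitary in $B_\infty$ implementing this equivalence to within $\varepsilon$ on that set. Lift it to a sequence of unitaries and take a sufficiently late term $u\in B$. Then $\dist(u\alpha(v)u^*,\PN(E))<\varepsilon$ for each $v$ in the finite set, and $\dist(u\alpha(q)u^*,E)<\varepsilon$ for each projection $q$ in it.

Exhausting $\V$ and letting $\varepsilon\to0$ gives the sequence $(u_n)$. The projections span a dense subspace of $D$, and the supports of the elements of $\V$ cover the Weyl groupoid. So Lemma~\ref{lem:cover} completes the proof.
\end{proof}

The uniqueness theorem and the classification now follow.

\begin{thm}[Theorem~\ref{thm:unique}]
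Let $A$ be a unital classifiable C$^*$-algebra. Any two C$^*$-diagonals of $A$ with Cantor spectrum whose Weyl groupoids have dynamic asymptotic dimension at most one are approximately unitarily equivalent.
\end{thm}
\begin{proof}
Both diagonals give locally free pairs by Proposition~\ref{prop:dad}. Apply Theorem~\ref{thm:general} to the identity map of $A$, once in each direction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
The implication from (ii) to (i) is clear. Conversely, $A$ and $B$ are classifiable and have real rank zero, so their tracial states are determined by their ordered $K_0$-groups. Thus, (i) gives an isomorphism $\alpha:A\to B$ by the classification theorem (\cite{Ph00,CGSTW}). Apply Theorem~\ref{thm:general} to $\alpha$ and to $\alpha^{-1}$.
\end{proof}

\begin{cor}\label{cor:CAR}
The one-dimensional diagonal of the CAR algebra constructed in \cite{KW}, and each of its finite tensor powers, is approximately unitarily equivalent to the standard diagonal.
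\end{cor}
\begin{proof}
The first claim is a case of Theorem~\ref{thm:unique}, as the standard diagonal has an AF groupoid. By Lemma~\ref{lem:cover}, applied to elementary tensors, the tensor product of approximately Cartan sequences between pairs with Cantor spectra is approximately Cartan. A tensor power of the standard pair is isomorphic to the standard pair, and all automorphisms of the CAR algebra are approximately inner. This proves the second claim.
\end{proof}

We turn to the diagonal of Evington and Sibbel. It is built from a homeomorphism $\rho$ of a compact metric space $Z$, using the topological graph with vertices $Z$, edges $Z\times\N$, domain map $(z,m)\mapsto z$ and range map $(z,m)\mapsto\rho(z)$. This graph has no regular vertices. Its C$^*$-algebra $A$ is therefore universal for a unital copy of $C(Z)$ and isometries $s_1,s_2,\dots$ with mutually orthogonal ranges such that
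\begin{equation}\label{eq:ES}
fs_m=s_m(f\circ\rho)\qquad(f\in C(Z),\ m\in\N).
\end{equation}
For the system $(Z,\rho)$ used in \cite{ES26a}, we have $A\cong\O_\infty$. The diagonal $D$ is generated by $C(Z)$ and the projections $s_\mu s_\mu^*$, and the supports of the normalisers $s_\mu s_\nu^*$ cover its Weyl groupoid.

\begin{thm}[Theorem~\ref{thm:Oinfty}]
Under any isomorphism $\theta:A\to\O_\infty$, the diagonal $D$ is approximately unitarily equivalent to the standard Cartan subalgebra $E\subseteq\O_\infty$.
\end{thm}
\begin{proof}
The total $K$-theory of $\O_\infty$ is generated by the class of the unit and its reductions. By Theorem~\ref{thm:known}(i), any two unital $^*$-homomorphisms $\O_\infty\to(\O_\infty)_\infty$ are therefore approximately unitarily equivalent.

The isometries $s_m$ define a unital embedding $\O_\infty\to A$. It sends $E$ into $D$ and each word in the generators into $\PN(D)$, and it is approximately unitarily equivalent to $\theta^{-1}$. So Lemma~\ref{lem:cover} gives $E\precsim\theta(D)$.

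For the converse, fix $n$ and choose a $1/n$-dense set $\{z_1,\dots,z_k\}\subseteq Z$. For each $j$, choose $j'$ such that $z_{j'}$ is within $1/n$ of $\rho(z_j)$. Let $q_1,\dots,q_k\in E$ be non-zero projections with sum $1$, and set $\varphi_n(f)=\sum_jf(z_j)q_j$. The groupoid of $E$ is purely infinite. Hence, there are isometries $s_{1,n},\dots,s_{n,n}\in\PN(E)$ with mutually orthogonal ranges and $s_{m,n}q_js_{m,n}^*\le q_{j'}$ for all $m$ and $j$. It follows that
\begin{equation}
\|\varphi_n(f)s_{m,n}-s_{m,n}\varphi_n(f\circ\rho)\|=\max_j|f(z_{j'})-f(\rho(z_j))|,
\end{equation}
which tends to zero as $n\to\infty$.

By \eqref{eq:ES}, we obtain a unital $^*$-homomorphism $\Phi:A\to(\O_\infty)_\infty$. Each element of $\Phi(D)$ is represented by a sequence in $E$, and each $\Phi(s_\mu s_\nu^*)$ by a sequence in $\PN(E)$. As $\Phi$ is approximately unitarily equivalent to $\theta$, we conclude as in the proof of Theorem~\ref{thm:general} that $\theta(D)\precsim E$.
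\end{proof}

It remains to prove that dimension one is optimal. The obstruction comes from commuting families of isometries.

\begin{lem}\label{lem:hex}
Let $D$ and $E$ be Cartan subalgebras with Cantor spectra in a unital C$^*$-algebra. Suppose that $\PN(D)$ contains isometries $s_0^i,s_1^i$, for $1\le i\le n$, such that $(s_0^i)^*s_1^i=0$ and $s_a^is_b^j=s_b^js_a^i$ whenever $i\neq j$. If $D\precsim E$, then the Weyl groupoid $\H$ of $E$ satisfies $\dad(\H)\ge n$.
\end{lem}
\begin{proof}
If a normaliser $b$ is close to an isometry, then $b|b|^{-1}$ is a normalising isometry close to it. So there are isometries in $\PN(E)$ that satisfy the given relations up to an error less than $1$. By Section~\ref{subsec:cartan}, their supports $S_a^i\subseteq\H$ satisfy these relations exactly. That is, each $S_a^i$ has full source, the ranges of $S_0^i$ and $S_1^i$ are disjoint, and $S_a^iS_b^j=S_b^jS_a^i$ for $i\ne j$.

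Fix a unit $y$ of $\H$. For $k\in\N^n$, set
\begin{equation}
p(k)=(S_0^1)^{k_1}\cdots(S_0^n)^{k_n}\,S_1^1\cdots S_1^n\cdot y.
\end{equation}
This point lies in the range of $(S_0^i)^{k_i}S_1^i$, and these ranges are disjoint for different values of $k_i$. So $p$ is injective. Moreover, increasing $k_i$ by one amounts to applying $S_0^i$. Hence, there is a compact open $K\subseteq\H$ containing an arrow from $p(k)$ to $p(k')$ whenever $\|k-k'\|_\infty\le1$.

Let $U_1,\dots,U_n$ be any clopen cover of the unit space. By the $n$-dimensional Hex theorem (\cite{Ga79}), for every $m$ one of the sets $p^{-1}(U_i)$ contains a path, with steps of $\ell^\infty$-length one, that joins two opposite faces of $\{1,\dots,m\}^n$. For some $i$, the subgroupoid generated by $K|_{U_i}$ thus has arbitrarily large orbits, and is not relatively compact. Therefore, $\dad(\H)>n-1$.
\end{proof}

Our examples remove isotropy by coupling the shift to a minimal system, as in \cite{SW25,ES26a}.

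\begin{thm}[Theorem~\ref{thm:sharp}]
For each $n\geq1$, there is a C$^*$-diagonal $D_n\subseteq\O_2$ with Cantor spectrum whose Weyl groupoid has dynamic asymptotic dimension $n$, and such that $D_n\not\precsim D_m$ whenever $m<n$.
\end{thm}
\begin{proof}
Let $\Omega$ be the product of $\{0,1\}^\N$ with the $2$-adic integers, and define $T:\Omega\to\Omega$ by $T(x,z)=(\sigma(x),z+1)$, where $\sigma$ is the shift. The Deaconu--Renault groupoid $\G_T$ is amenable. It is principal because the odometer has no periodic points. It is minimal because the orbit of $(x,z)$ contains $(\mu\sigma^k(x),z+k-|\mu|)$ for every word $\mu$ and every $k\geq0$. The two inverse branches of $T$ are bisections with full source and disjoint ranges.

We claim that $\dad(\G_T)\le1$. Let $K_m$ be the set of arrows $(\omega,k-l,\omega')$ with $T^k\omega=T^l\omega'$ and $0\le k,l\le m$. These compact open sets exhaust $\G_T$. Choose $j$ with $2^{j-1}\ge m$, and let $h(\omega)\in\{0,\dots,2^j-1\}$ be the residue of the second coordinate modulo $2^j$. Put $U_0=\{h<2^{j-1}\}$ and $U_1=\Omega\setminus U_0$.

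For an arrow in $K_m|_{U_i}$, the integers $h(\omega)+k$ and $h(\omega')+l$ are congruent modulo $2^j$ and differ by less than $2^j$, so they are equal. With $M=2^j+m$, it follows that $T^{M-h(\omega)}\omega=T^{M-h(\omega')}\omega'$. This relation is transitive, so $K_m|_{U_i}$ generates a subgroupoid of $K_M$. This proves the claim.

The groups $K_0$ and $K_1$ of $C_r^*(\G_T)$ are the cokernel and kernel of $1-T_*$ on $C(\Omega,\Z)$, where $T_*f(\omega)=\sum_{T\omega'=\omega}f(\omega')$ (see \cite[Section 6]{FKPS19}). The space $C(\Omega,\Z)\otimes\Q$ is a union of finite-dimensional $T_*$-invariant subspaces, consisting of the functions of finitely many digits of $x$ and $z$. On each of them, a power of $T_*$ maps into the functions of $z$ alone, and there $T_*$ acts as twice a permutation. So every eigenvalue has modulus $0$ or $2$, and $1-T_*$ is rationally invertible.

Let $\G$ be the product of $\G_T$ with the AF groupoid of the universal UHF algebra. Then $\G$ is minimal and principal, with $\dad(\G)\le1$. Its C$^*$-algebra is classifiable and traceless, and has trivial $K$-theory. Hence, it is isomorphic to $\O_2$. Define $D_n$ to be the diagonal of $C_r^*(\G^n)\cong\O_2^{\otimes n}\cong\O_2$.

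We have $\dad(\G^n)\le n$. The inverse branches of $T$ in the $n$ factors provide isometries as in Lemma~\ref{lem:hex}. Applying that lemma with $E=D_n$ shows that $\dad(\G^n)=n$. Applying it with $E=D_m$ shows that $D_n\not\precsim D_m$ for $m<n$.
\end{proof}

We close with two remarks on the meaning and the scope of these results.

\begin{rmk}
Suppose that $D\precsim E$ is witnessed by unitaries $u_n$, and put $E_n=u_n^*Eu_n$. Then $D$ is exactly the set of limits of convergent sequences $e_n\in E_n$. Indeed, any such limit commutes with $D$, which is maximal abelian. It follows in the same way that $\Nor(D)$ is exactly the set of limits of convergent sequences $a_n\in\Nor(E_n)$. So Theorem~\ref{thm:unique} says that the unitary conjugates of a single one-dimensional diagonal approximate every other one, together with its normalisers. In $\O_2$, Theorem~\ref{thm:general} also exhibits the standard Cartan subalgebra as a limit of conjugates of the diagonal $D_1$, and vice versa.
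\end{rmk}

\begin{rmk}\label{rmk:limits}
If $(A,D)$ is a locally free pair, then $K_1(A)$ is torsion-free. Indeed, $\Lambda$ lifts a torsion class to torsion classes in the free groups $K_1(U_n)$ for large $n$, and $\pi_n$ maps these back to the original class.

Some hypothesis on the spectrum is needed as well. If $D\precsim E$, then the image of $K_*(D)$ in $K_*(A)$ is contained in that of $K_*(E)$. For the unital diagonals of \cite[Theorem C]{ES26a}, the map $K_1(D)\to K_1(A)$ is surjective. When $K_1(A)\neq0$, they are therefore not approximately unitarily equivalent to any diagonal with Cantor spectrum. We do not know whether there is a natural class of diagonals, occurring in every classifiable C$^*$-algebra, for which uniqueness holds.
\end{rmk}

\end{document}
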